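\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sa}{\mathsf{a}}

\begin{document}

\title{Sharp Scattering Bounds for Critical Radial Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the scattering norm of a radially symmetric wave map on $\R^{1+2}$ grows with its energy $E$. For the target $\bS^m$, Chiodaroli-Krieger-L\"uhrmann bounded this norm by an unspecified function $K(E)$. We prove that the least such function is comparable to $\sqrt{E\log(2+E)}$, for spheres and for all compact symmetric spaces. For an arbitrary compact target we prove the bound $C\sqrt{E}\,e^{CE}$, and we show that exponential growth occurs for hyperbolic surfaces. The result for symmetric spaces rests on a pointwise estimate for large solutions, obtained from the maximum principle in the spectral parameter of the Lax pair.
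\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N\subset\R^n$ be a closed, connected, isometrically embedded Riemannian manifold of positive dimension. We study radially symmetric maps $\phi\colon\R^{1+2}\to N$ solving the wave maps equation
\begin{equation*}\tag{WM}
 \Box\phi\perp T_\phi N,\qquad \Box=-\partial_t^2+\Delta .
\end{equation*}
The energy
\[
 E[\phi]=\frac12\int_{\R^2}|\nabla_{t,x}\phi|^2\,dx
\]
is conserved and scale invariant. Initial data are called classical if they are smooth and if, outside a compact set, the position is constant and the velocity is zero. For every such $N$, radial classical data have a unique global smooth solution, which is radial \cite{CTZ1,Struwe1,Struwe2} and scatters to free waves \cite{CTZ2,Nahas}. Throughout, a \emph{radial wave map} means one of these solutions.

Chiodaroli-Krieger-L\"uhrmann \cite{CKL} introduced a scattering norm $S$ for this problem, which we recall in Section~\ref{sec:spaces}. Set
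\[
 K_N(E):=\sup\bigl\{\|\phi\|_S:\ \phi \text{ is a radial wave map into } N,\ E[\phi]\le E\bigr\}.
\]
The a priori bound in their main theorem says that $K_{\bS^m}(E)<\infty$ for every $E$. Our first result determines this function up to a constant factor.

\begin{thm}\label{thm:main}
Let $N$ be the sphere $\bS^m$, $m\ge1$, or any compact Riemannian symmetric space. There is $C=C(N)$ such that for all $E>0$,
\[
 C^{-1}\sqrt{E\log(2+E)}\le K_N(E)\le C\sqrt{E\log(2+E)} .
\]
\end{thm}

Our second result removes all assumptions on the compact target. The growth rate then changes.

\begin{thm}\label{thm:general}
For every closed manifold $N$ there is $C=C(N)$ such that for all $E>0$,
\[
 K_N(E)\le C\sqrt{E}\,e^{CE}.
\]
If $N$ is a closed surface of constant curvature $-1$, then $K_N(E)\ge C^{-1}e^{E/(8\pi)}$ for all $E\ge C$.
\end{thm}

Both upper bounds are derived from estimates for an intrinsic quantity. Let $r=|x|$, $u=t-r$, $v=t+r$, and
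\begin{equation}\label{eq:X}
\begin{gathered}
 a=\sqrt{v-u}\,\partial_v\phi,\qquad b=\sqrt{v-u}\,\partial_u\phi,\\
 \alpha(v)=\sup_{u<v}|a(u,v)|,\qquad \beta(u)=\sup_{v>u}|b(u,v)|,\qquad
 \|\phi\|_X=\|\alpha\|_{L^2(\R)}+\|\beta\|_{L^2(\R)} .
\end{gathered}
\end{equation}
Fix $\kappa>0$ such that the curvature tensor of $N$ satisfies $|R(Y_1,Y_2)Y_3|\le\kappa|Y_1||Y_2||Y_3|$.

\begin{thm}\label{thm:X}
Let $\phi$ be a radial wave map into $N$ of energy $E$.
\begin{enumerate}
 \item[(i)] If $N$ is a compact symmetric space, then $\|\phi\|_X^2\le C(N)E$. For spheres the constant is absolute.
 \item[(ii)] In general, $\|\phi\|_X^2\le CEe^{C\kappa E}$ with an absolute constant $C$.
\end{enumerate}
\end{thm}

In particular, radial wave maps into spheres of any energy satisfy the local energy decay estimate and the null form estimate
\[
 \sup_{r>0}\int_\R r|\nabla_{t,x}\phi(t,r)|^2\,dt\le CE,\qquad
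 \iint_{u<v}(v-u)^2|\partial_u\phi|^2|\partial_v\phi|^2\,du\,dv\le CE^2 ,
\]
with the same powers of $E$ as free waves.

\subsection{History and motivation}

Christodoulou-Tahvildar-Zadeh \cite{CTZ1,CTZ2} proved regularity of radial wave maps of small energy, and regularity and decay for large energy under a convexity condition on the target. Struwe \cite{Struwe1,Struwe2} removed that condition from the regularity theorem, and Nahas \cite{Nahas} removed it from the scattering theorem. Zhou \cite{Zhou} later gave another proof of small energy regularity, based on a div-curl lemma. These results do not bound a scattering norm in terms of the energy alone.

Without symmetry, Sterbenz-Tataru \cite{ST1,ST2} proved regularity and scattering below the energy of the least nontrivial harmonic map. They point out in \cite{ST2} that a constructive bound in terms of the energy would be desirable and does not seem to follow directly from their results. For hyperbolic targets, bounds depending only on the energy are due to Krieger-Schlag \cite{KS} and Tao \cite{Tao1}. The closest work to ours is \cite{CKL}, which treats radial maps into spheres at all energies and anticipates an extension to compact targets. All these bounds are proved by contradiction and compactness, and come with no rate. We know of no earlier explicit bound for large radial wave maps. For the defocusing quintic wave equation on $\R^{1+3}$, Tao \cite{Tao2} obtained a bound that is exponential in a power of the energy.

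Radial wave maps into symmetric spaces are known to be integrable. The Lax pair that we use is due to Belinski-Zakharov \cite{BZ} and Maison \cite{Maison}; see also \cite{MY,BTZ}. Abel transforms were used for the related characteristic initial value problem by Hauser-Ernst \cite{HE}. Subharmonicity of the logarithm of the norm of a transfer matrix is a familiar tool since Herman \cite{Herman}. As far as we know, their use to prove a priori estimates for (WM) is new.

We do not determine the best constant in the exponent in Theorem~\ref{thm:general}, and all our arguments use radial symmetry.

\subsection{Overview of the proofs}

The proofs use the global regularity theorem quoted above, but not the results of \cite{CKL}.

\medskip
\noindent{\it Symmetric targets.} Along an incoming light ray, $a$ changes by a covariant integral of $b/(v-u)$. This integral is the derivative, at one value of the spectral parameter, of the transport matrix $T$ of the Lax pair along the ray. The function $\log\|T\|$ is subharmonic in a half-plane. Since the structure group is compact, it vanishes on part of the boundary. On the rest of the boundary, flatness bounds it by the incoming data. The Poisson formula then bounds $|a|$ by a fixed positive \emph{linear} operator applied to the modulus of the incoming data, whatever the size of the solution.

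\medskip
\noindent{\it General targets.} The same linear operator appears in an exact formula, with a curvature error that is harmless for small energy. For large energy we show that a double cone cannot contain four disjoint double cones that each carry all but a fixed amount of its energy. This is a quantitative form of Struwe's non-concentration argument \cite{Struwe2}, with constants independent of $E$. An induction on the energy, in the spirit of Bourgain \cite{Bourgain}, then cuts the time axis into $e^{C\kappa E}$ intervals of small energy.

\medskip
\noindent{\it From $X$ to $S$.} For every target we prove $\|\phi\|_S^2\lesssim\|\phi\|_X^2\log(2+\|\phi\|_X)$. The logarithm counts the dyadic frequencies at which the nonlinear errors along a given light ray are not small.

\medskip
\noindent{\it Organization of the paper.} Sections~\ref{sec:prelim} and~\ref{sec:spaces} contain the basic identities and the function spaces. The two parts of Theorem~\ref{thm:X} are proved in Sections~\ref{sec:max} and~\ref{sec:general}. Section~\ref{sec:freq} deduces the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:general}, and Section~\ref{sec:lower} gives the lower bounds.

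\section{Preliminaries}\label{sec:prelim}

\noindent{\it Notation and conventions.} Implicit constants never depend on $\phi$ or $E$. In Section~\ref{sec:general} they are absolute. Elsewhere they may depend on $N$ and on the exponents fixed in Section~\ref{sec:spaces}. Subscripts $t,r,u,v$ on $\phi$ denote derivatives. We write $\phi_k=P_k\phi$ for the spatial Littlewood-Paley pieces, where the symbol $\varphi_0$ of $P_0$ is radial and supported in $\{\frac12\le|\xi|\le2\}$. Matrices carry the operator norm $\|\cdot\|$. We denote by $\cM$ the Hardy-Littlewood maximal operator on $\R$, and put $\cM_{3/2}f=(\cM|f|^{3/2})^{2/3}$. Both operators are bounded on $L^2(\R)$.

\medskip
\noindent{\it Null variables.} A radial wave map is a smooth function of $(u,v)$ on $\{u\le v\}$. If $D$ is the pull-back connection, then (WM) reads
\begin{equation}\label{eq:wm}
 D_u\phi_v=D_v\phi_u=\frac{\phi_v-\phi_u}{2(v-u)} ,
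\end{equation}
or equivalently
\begin{equation}\label{eq:ab}
 D_ua=-\frac{b}{2(v-u)},\qquad D_vb=\frac{a}{2(v-u)} .
\end{equation}
Time reversal exchanges the roles of $a$ and $b$. In the ambient space we have $|\Box\phi|\lesssim|\phi_u||\phi_v|$.

\medskip
\noindent{\it Local energy.} Let $M(u,v)=\int_0^r|\nabla_{t,x}\phi(t,\rho)|^2\rho\,d\rho$. The local conservation of energy gives
\begin{equation}\label{eq:M}
 \partial_vM=|a|^2,\qquad \partial_uM=-|b|^2,\qquad M(u,u)=0,\qquad 0\le M\le E .
\end{equation}
For an interval $I=[u,v]$ we write
\[
 \mu(I)=M(u,v),\qquad \Delta(I)=\{(u',v'):u\le u'\le v'\le v\}.
\]
Thus $\mu$ is continuous and increasing in $I$, and $\Delta(I)$ is the double cone over $I$. From \eqref{eq:ab} we also obtain the virial identity
\begin{equation}\label{eq:virial}
 \partial_v\bigl((v-u)|b|^2\bigr)-\partial_u\bigl((v-u)|a|^2\bigr)=|a+b|^2 .
\end{equation}

\medskip
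\noindent{\it Averages.} For $h>0$ let $\vartheta_h(s)=h^{-1}(1+|s|/h)^{-2}$, and for $f\ge0$ write $\bar f=\vartheta_1*f$. Then
\begin{equation}\label{eq:bar}
 \bar f(s+s')\le(1+|s'|)^2\bar f(s),\qquad \vartheta_1*\bar f\sim\bar f .
\end{equation}
If $\cK$ is a bounded, rapidly decreasing kernel on $\R^2$ and $Y\ge0$ is radial, then
\begin{equation}\label{eq:conv}
 (|\cK|*Y)(r)\lesssim\frac1{1+r}\int_0^\infty\frac{Y(r')\,r'\,dr'}{(1+|r-r'|)^{10}} .
\end{equation}
This follows by integrating in the angle, since $|x-y|\gtrsim\bigl||x|-|y|\bigr|+|x|\,\angle(x,y)$.

\medskip
\noindent{\it An Abel kernel.} For $w<u<v$ define
\[
 \omega(w)=\omega_{u,v}(w)=\frac{(v-u)^{1/2}}{\pi\,(u-w)^{1/2}(v-w)^{3/2}} .
\]
The elementary integral $\int_{u'}^u\frac{dw}{(v-w)\sqrt{(u-w)(w-u')}}=\frac{\pi}{\sqrt{(v-u)(v-u')}}$ gives
\begin{equation}\label{eq:abel}
 \int_{u'}^u\omega(w)\sqrt{\frac{v-w}{w-u'}}\,dw=\frac1{\sqrt{v-u'}},\qquad u'<u .
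\end{equation}

\begin{lem}\label{lem:kernel}
Let $\Xi\ge0$ satisfy $\int_{v'-\ell}^{v'}\Xi(w,v')^4\,dw\le\ell$ for all $v'\in\R$ and $\ell>0$. Then for $f\ge0$ and $u<v$,
\[
 \int_{-\infty}^u\omega(w)\int_w^v\frac{\Xi(w,v')f(v')}{\sqrt{v'-w}}\,dv'\,dw\lesssim\cM_{3/2}f(v),
\]
with an absolute constant.
\end{lem}

\begin{proof}
By translation and scaling we take $u=-1$ and $v=0$. The left-hand side is $\int_{-\infty}^0\cK(v')f(v')\,dv'$, where
\[
 \cK(v')=\frac1\pi\int_{-\infty}^{\min(-1,v')}\frac{\Xi(w,v')\,dw}{|w|^{3/2}\sqrt{(-1-w)(v'-w)}} .
\]
Apply H\"older's inequality with exponents $4$ and $\frac43$ on each dyadic range of $|w|$, and use $\int_0^\infty(s(s+\delta))^{-2/3}ds=C\delta^{-1/3}$. This gives $\cK(v')\lesssim|1+v'|^{-1/4}$ for $-2\le v'\le0$ and $\cK(v')\lesssim|v'|^{-3/2}$ for $v'\le-2$. The first bound lies in $L^3([-2,0])$, so that part contributes $O(\cM_{3/2}f(0))$. The second part contributes $O(\cM f(0))$.
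\end{proof}

\section{Function spaces}\label{sec:spaces}

We recall the norm of \cite[Section 3]{CKL}. It involves Strichartz exponents $2\le q,p\le\infty$ with $\frac1q+\frac1p<\frac12$ and weights $0<\lambda<1$. In \cite{CKL} the suprema are written over these entire ranges. The linear estimates are not uniform up to the excluded endpoints: as $\lambda\to0$, for example, one reaches the $L^2_tL^\infty_x$ norm, which diverges for nonzero radial free waves. We therefore let $(\frac1q,\frac1p)$ and $\lambda$ range over fixed nonempty compact subsets of the admissible ranges. Our theorems hold for every such choice. Put
\[
 \|\psi\|_{Str}=\sup_{q,p}\|\psi\|_{L^q_tL^p_x},\qquad
 \|\psi\|_{W}=\sup_\lambda\|1_{\{r>1\}}r^{-\lambda}\psi\|_{L^2_tL^\infty_x},\qquad
 \|\psi\|_{LE}=\sup_{\ell\in\Z}\|1_{\{r\sim2^\ell\}}r^{-\frac12}\psi\|_{L^2_tL^2_x}.
\]

\begin{defn}
The norm $\|\psi\|_{Z^\pm}$ is the infimum, over all decompositions $\psi=\psi'+\psi''$, of
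\[
 \sup_{0<\lambda'\le\frac12}\|r^{\lambda'}\psi'\|_{L^2_{t\pm r}L^\infty_{t\mp r}}
 +\sup_\lambda\sum_{\ell\in\Z}\|1_{\{r\sim2^\ell\}}r^\lambda\psi''\|_{Str}
 +\|\psi'\|_{W\cap LE}+\|\psi''\|_{W\cap LE}.
\]
For radial $\psi$ at unit spatial frequency, let
\[
 \|\psi\|_{S_0}=\|\nabla_{t,x}\psi\|_{L^\infty_tL^2_x}+\|\nabla_{t,x}\psi\|_{Str}+\|\psi\|_W+\|\nabla_{t,x}\psi\|_{LE}+\sum_\pm\|(\partial_t\pm\partial_r)\psi\|_{Z^\pm}.
\]
Finally, $\|\psi\|_{S_k}=\|\psi(2^{-k}\,\cdot)\|_{S_0}$ and $\|\phi\|_S^2=\sum_{k\in\Z}\|\phi_k\|_{S_k}^2$.
\end{defn}

All parts of this norm are controlled by one pointwise condition. We say that a radial function $\psi$ is \emph{dominated by} $H\ge0$ if
\begin{equation}\label{eq:dom}
 |\partial_v\psi|\lesssim\frac{\bar H(v)}{(1+r)^{1/2}}+\frac{\bar H(u)}{(1+r)^{3/2}},\qquad
 |\partial_u\psi|\lesssim\frac{\bar H(u)}{(1+r)^{1/2}}+\frac{\bar H(v)}{(1+r)^{3/2}} .
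\end{equation}

\begin{lem}\label{lem:dom}
If $\psi$ has spatial Fourier support in $\{|\xi|\sim1\}$ and is dominated by $H$, then $\|\psi\|_{S_0}\lesssim\|H\|_{L^2}$.
\end{lem}

\begin{proof}
Let $\Phi_\pm=(1+r)^{-1/2}\bar H(t\pm r)$. Since $\psi$ is recovered from $\nabla_x\psi$ by convolution with a Schwartz function, \eqref{eq:conv} gives $|\psi|+|\nabla_{t,x}\psi|\lesssim\Phi_++\Phi_-$. The numbers $H_j=\sup_{[j,j+1]}\bar H$ satisfy $\sum_jH_j^2\lesssim\|H\|_{L^2}^2$ by \eqref{eq:bar}. For $p\ge2$ and $0\le\lambda<1$, the embedding $\ell^2\subset\ell^p$ yields
\[
 \|(1+r)^{-\lambda}\Phi_\pm(t)\|_{L^p_x}^2\lesssim\sum_{j\in\Z}(1+|t-j|)^{-(1-\frac2p+2\lambda)}H_j^2 .
\]
Taking the $L^{q/2}_t$ norm bounds the $L^\infty_tL^2_x$, $Str$ and $W$ norms of $\Phi_\pm$ by $C\|H\|_{L^2}$. The $LE$ norm is bounded because $\int_\R\Phi_\pm^2\,dt\lesssim r^{-1}\|H\|_{L^2}^2$.

For the $Z^+$ norm, split $\partial_v\psi=\psi'+\psi''$ pointwise with $|\psi'|\lesssim\Phi_+$ and $|\psi''|\lesssim(1+r)^{-1}\Phi_-$. Then $r^{\lambda'}|\psi'|\lesssim\bar H(t+r)$ for $0<\lambda'\le\frac12$, and the sum over $\ell$ converges since $\sum_\ell2^{\lambda\ell}(1+2^\ell)^{-1}<\infty$. The $Z^-$ norm is treated in the same way.
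\end{proof}

\section{A maximum principle for symmetric targets}\label{sec:max}

In this section we prove Theorem~\ref{thm:X}(i). Let $g$ be a smooth radial wave map into an orthogonal group with its standard bi-invariant metric. The one-form $J=\frac12g^{-1}dg=J_u\,du+J_v\,dv$ takes values in real skew-symmetric matrices. The Maurer-Cartan equation and the wave maps equation give
\begin{equation}\label{eq:J}
 \partial_uJ_v+[J_u,J_v]=\partial_vJ_u-[J_u,J_v]=\frac{J_v-J_u}{2(v-u)} .
\end{equation}
For a wave map $\phi$ into $\bS^m$ we take $g=1-2\phi\phi^\dagger$. Then $J=\phi\,d\phi^\dagger-d\phi\,\phi^\dagger$, so $\|J_v\|=|\phi_v|$, and \eqref{eq:J} can be checked directly from \eqref{eq:wm}. The main result of the section is the following estimate.

\begin{prop}\label{prop:max}
Let $\sa=\sqrt{v-u}\,\|J_v\|$. For all $u_0<u<v$,
\begin{equation}\label{eq:max}
 \sa(u,v)\le\sa(u_0,v)+\frac12\int_{u_0}^u\omega_{u,v}(w)\,p(w)\,dw,\qquad
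 p(w):=\int_w^v\frac{\sa(u_0,v')}{\sqrt{v'-w}}\,dv' .
\end{equation}
\end{prop}

For a constant $w$ and a smooth branch $\sigma$ of $\sqrt{(w-v)/(w-u)}$, the Lax connection is
\[
 \cL=(1-\sigma)J_u\,du+(1-\sigma^{-1})J_v\,dv .
\]
It is flat, that is, $\partial_u\cL_v-\partial_v\cL_u+[\cL_u,\cL_v]=0$. Indeed, after inserting \eqref{eq:J}, the coefficient of $[J_u,J_v]$ is
\[
 -(1-\sigma^{-1})-(1-\sigma)+(1-\sigma)(1-\sigma^{-1})=0 ,
\]
and the remaining terms cancel because $\partial_v\sigma=\partial_u\sigma^{-1}=\frac{\sigma-\sigma^{-1}}{2(v-u)}$.

The \emph{transport} along a path is the final value of the solution of $d\Psi=\Psi\cL$ that starts at the identity. By Gronwall's inequality, the logarithm of its norm is at most the integral of the norm of the Hermitian part of $\cL$. In particular, the transport is orthogonal when $\sigma$ is real along the path.

\begin{lem}\label{lem:rect}
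Let $u_0<w<v$. On the rectangle $u_0\le u'\le w\le v'\le v$ let
\begin{equation}\label{eq:lambda}
 \lambda=\sqrt{\frac{v'-w}{w-u'}}
\end{equation}
and let $\sigma=i\lambda$ or $\sigma=-i\lambda$. Then the transport from $(u_0,v)$ to $(w,v)$ along $\{v'=v\}$ has norm at most $e^{p(w)}$.
\end{lem}

\begin{proof}
In the coordinates $u'=w-\xi_1^2$, $v'=w+\xi_2^2$ we have
\[
 \lambda\,du'=-2\xi_2\,d\xi_1,\qquad \lambda^{-1}dv'=2\xi_1\,d\xi_2 .
\]
Hence $\cL$ is smooth and flat on the closed rectangle, including the corner $(w,w)$ on the axis. We may therefore compute the transport along the other three sides. Both forms above restrict to zero on the sides $\xi_1=0$ and $\xi_2=0$, so the transports along these sides are orthogonal. On the side $u'=u_0$ the Hermitian part of $\cL$ has norm
\[
 \lambda^{-1}\|J_v\|\,dv'=\sqrt{\frac{w-u_0}{v'-u_0}}\,\frac{\sa(u_0,v')}{\sqrt{v'-w}}\,dv'\le\frac{\sa(u_0,v')}{\sqrt{v'-w}}\,dv' . \qedhere
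\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
Put $d=v-u$. For $\operatorname{Im}s>0$ and $u_0\le u'\le u$, define
\[
 \sigma(u',s)=\frac{s\sqrt d}{\sqrt{d+(1-s^2)(u-u')}},\qquad w(s)=u+\frac d{1-s^2}.
\]
The radicand avoids $(-\infty,0]$, and we use the principal branch. Then $\sigma$ is holomorphic in $s$ and $\sigma^2=(w-v)/(w-u')$. Let $T(s)$ be the transport of $(1-\sigma)J_u\,du'$ along the segment from $(u_0,v)$ to $(u,v)$.

The functions $u'\mapsto|w-v|^{1/2}|w-u'|^{-1/2}$, $w\in\mathbb C$, are uniformly integrable on $[u_0,u]$. Hence $T$ and $T^{-1}$ are bounded and holomorphic in the upper half-plane and continuous up to the real axis. It follows that $\log\|T\|$ is bounded and subharmonic.

We now examine its boundary values. For $-1\le s\le1$ the function $\sigma$ is real, so $\|T(s)\|=1$. For real $s$ with $|s|>1$ we have $w=w(s)<u$, and the radicand equals $(s^2-1)(u'-w)$. Thus $\sigma$ is real for $u'>w$, and it equals $\pm i\lambda$ with a fixed sign for $u'<w$. Therefore $\|T(s)\|=1$ if $w\le u_0$, and Lemma~\ref{lem:rect} gives $\log\|T(s)\|\le p(w)$ if $w>u_0$.

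Set $p(w)=0$ for $w\le u_0$. For $s>1$ we have $s^{-2}=(u-w)/(v-w)$, and so $\frac2\pi s^{-2}ds=\sqrt d\,\omega(w)\,dw$. Comparison with the Poisson integral gives, for $\delta>0$,
\begin{equation}\label{eq:poisson}
 \log\|T(i\delta)\|\le\frac2\pi\int_1^\infty\frac{\delta\,p(w(s))}{s^2+\delta^2}\,ds\le\delta\sqrt d\int_{u_0}^u\omega(w)p(w)\,dw .
\end{equation}

Next we expand at $s=0$. Let $U(u')$ be the orthogonal matrix solving $\partial_{u'}U=UJ_u(u',v)$ with $U(u_0)=1$. Since $\sigma=s\sqrt d\,(v-u')^{-1/2}+O(s^3)$, variation of constants yields
\[
 T(s)=\bigl(1-s\sqrt d\,B+O(s^2)\bigr)U(u),\qquad B=\int_{u_0}^u\frac{UJ_uU^{-1}}{\sqrt{v-u'}}\,du' .
\]
The matrix $B$ is real and skew-symmetric, so $iB$ is Hermitian with symmetric spectrum. Hence $\|T(i\delta)\|=1+\delta\sqrt d\,\|B\|+O(\delta^2)$. Letting $\delta\to0$ in \eqref{eq:poisson}, we obtain $\|B\|\le\int_{u_0}^u\omega p\,dw$. Finally, \eqref{eq:J} gives
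\[
 \partial_{u'}\bigl(\sqrt{v-u'}\,UJ_vU^{-1}\bigr)=-\frac{UJ_uU^{-1}}{2\sqrt{v-u'}} .
\]
Thus $\sa(u,v)\le\sa(u_0,v)+\frac12\|B\|$, which is \eqref{eq:max}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}(i)]
For the sphere, $\sa=|a|$. For a general compact symmetric space, send each point to its geodesic symmetry, viewed in a faithful orthogonal representation of the compact isometry group. This Cartan map is an immersion and takes geodesics to geodesics. Its composition with $\phi$ is therefore a wave map $g$ as above, and $\sa\sim|a|$ by compactness.

Let $f(v')=1_{\{v'>u_0\}}|a(u_0,v')|$. Then $\|f\|_{L^2}^2\le E$ by \eqref{eq:M}. Proposition~\ref{prop:max} and Lemma~\ref{lem:kernel} with $\Xi=1$ give
\[
 \sup_{u_0\le u<v}|a(u,v)|\lesssim f(v)+\cM_{3/2}f(v).
\]
Taking $L^2$ norms and letting $u_0\to-\infty$, we obtain $\|\alpha\|_{L^2}^2\lesssim E$. Time reversal gives the same bound for $\beta$.
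\end{proof}

\begin{rem}
Since $\int_{-\infty}^u\omega(w)\sqrt{v-w}\,dw=1$, Proposition~\ref{prop:max} also shows that every radial wave map into a sphere obeys $|a(u,v)|\le2\sup_{u_0\le v'\le v}|a(u_0,v')|$ for $u_0<u<v$.
\end{rem}

\section{General targets}\label{sec:general}

In this section we prove Theorem~\ref{thm:X}(ii). For a compact interval $I$, let $\alpha_I$ and $\beta_I$ be defined as in \eqref{eq:X} with the suprema restricted to $\Delta(I)$, and extend them by zero outside $I$.

\subsection{Small double cones and exterior regions}

\begin{prop}\label{prop:small}
There is an absolute constant $c_0>0$ with the following property. If $\varepsilon=c_0/\kappa$ and $\mu(I)\le2\varepsilon$, then
\[
 \|\alpha_I\|_{L^2}^2+\|\beta_I\|_{L^2}^2\lesssim\mu(I).
\]
\end{prop}

\begin{proof}
Write $\mu=\mu(I)$, which we may assume to be positive, and let $u_0$ be the left endpoint of $I$. On $\Delta(I)$ choose an orthonormal frame along $\phi$ that is parallel on $\{u=u_0\}$ and on every line $\{v=\mathrm{const}\}$. We identify tangent vectors with their components. Then $D_u=\partial_u$ and $D_v=\partial_v+\Gamma$, where $\Gamma(u_0,\cdot)=0$ and $\partial_u\Gamma$ is the matrix of $R(\phi_u,\phi_v)$. By the Cauchy-Schwarz inequality and \eqref{eq:M},
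\begin{equation}\label{eq:Gamma}
 \|\Gamma(u,v)\|\le\kappa\int_{u_0}^u\frac{|a||b|}{v-u'}\,du'\le\frac{\kappa\,\mu^{1/2}\alpha_I(v)}{\sqrt{v-u}} .
\end{equation}

Fix $(u,v)\in\Delta(I)$ with $u<v$, and let $u_0<w<u$. For $\lambda$ as in \eqref{eq:lambda}, we have
\[
 \partial_{v'}\lambda=-\partial_{u'}\lambda^{-1}=\frac{\lambda+\lambda^{-1}}{2(v'-u')} .
\]
Together with \eqref{eq:wm}, this gives $\partial_{u'}(\lambda^{-1}\phi_v)+\partial_{v'}(\lambda\phi_u)=-\lambda\Gamma\phi_u$. We integrate over the rectangle $[u_0,w]\times[w,v]$, using the coordinates of Lemma~\ref{lem:rect}, and obtain
\begin{equation}\label{eq:stokes}
 \int_{u_0}^w(\lambda\phi_u)(u',v)\,du'=\int_w^v(\lambda^{-1}\phi_v)(u_0,v')\,dv'-\int_w^v\!\!\int_{u_0}^w\lambda\Gamma\phi_u\,du'\,dv' .
\end{equation}
Multiply by $\omega(w)$ and integrate over $u_0<w<u$. By \eqref{eq:abel} and \eqref{eq:ab}, the left-hand side becomes
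\[
 \int_{u_0}^u\frac{\phi_u(u',v)}{\sqrt{v-u'}}\,du'=2\bigl(a(u_0,v)-a(u,v)\bigr).
\]
Let $f=1_I|a(u_0,\cdot)|$. By \eqref{eq:Gamma}, the right-hand side of \eqref{eq:stokes} is bounded in modulus by
\[
 \int_w^v\frac{f(v')+\kappa\mu\,\Xi(w,v')\,\alpha_I(v')}{\sqrt{v'-w}}\,dv',\qquad
 \Xi(w,v')=\mu^{-1/2}\int_{u_0}^w\frac{v'-w}{v'-u'}\,\frac{|b(u',v')|}{\sqrt{w-u'}}\,du' .
\]
We extend $\Xi$ by zero outside $\Delta(I)$. For $v'-w\le\ell$, the function $\Xi(\cdot,v')$ is bounded by the convolution of $\mu^{-1/2}1_{[u_0,v']}|b(\cdot,v')|$ with $1_{\{s>0\}}s^{-1/2}\min(1,\ell/s)$. The first factor has $L^2$ norm at most $1$, and the second has $L^{4/3}$ norm $C\ell^{1/4}$. Young's inequality gives $\int_{v'-\ell}^{v'}\Xi^4\,dw\lesssim\ell$. Lemma~\ref{lem:kernel} now yields
\[
 \alpha_I\lesssim f+\cM_{3/2}f+\kappa\mu\,\cM_{3/2}\alpha_I .
\]
We have $\|f\|_{L^2}^2=\mu$, and $\alpha_I\in L^2$ because $\phi$ is smooth. For small $c_0$ the last term can be absorbed in $L^2$. The bound for $\beta_I$ follows by time reversal.
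\end{proof}

Outside a light cone no smallness is needed.

\begin{lem}\label{lem:ext}
For every $t_0\in\R$,
\[
 \int_{t_0}^\infty\sup_{u\le t_0}|a(u,v)|^2\,dv\lesssim E .
\]
\end{lem}

\begin{proof}
We take $t_0=0$. By \eqref{eq:ab}, for $u\le0<v$,
\[
 |a(u,v)|\le|a(0,v)|+\frac12\int_0^\infty\frac{|b(-s,v)|}{v+s}\,ds .
\]
The first term is controlled by \eqref{eq:M}. Let $M_0(s)=M(-s,s)$. The Cauchy-Schwarz inequality, the layer cake formula and the monotonicity of $\mu$ give
\begin{align*}
 \Bigl(\int_0^\infty\frac{|b(-s,v)|}{v+s}\,ds\Bigr)^2
 &\lesssim\frac1v\int_0^\infty|b(-s,v)|^2\min\Bigl(\frac sv,\frac vs\Bigr)^{1/2}ds\\
 &=\frac1v\int_0^1\bigl(M(-\tau^{-2}v,v)-M(-\tau^2v,v)\bigr)\,d\tau\\
 &\le\frac1v\int_0^1\bigl(M_0(\tau^{-2}v)-M_0(\tau^2v)\bigr)\,d\tau .
\end{align*}
Since $M_0$ is increasing with values in $[0,E]$, the integral of the last line over $v>0$ is at most $4E\int_0^1\log(1/\tau)\,d\tau$.
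\end{proof}

\subsection{Energy cannot stay trapped}

We first show that a small double cone forces a definite amount of kinetic energy nearby. Note that $|a+b|^2=2r|\phi_t|^2$. We write $6L$ for the interval concentric with $L$ and six times as long.

\begin{lem}\label{lem:kinetic}
If $\mu(L)=\varepsilon$, then $\iint_{\Delta(6L)}|a+b|^2\,du\,dv\gtrsim\varepsilon|L|$.
\end{lem}

\begin{proof}
By translation and scaling we take $L=[-1,1]$. By Proposition~\ref{prop:small}, there is an absolute constant $0<\theta\le\frac12$ such that
\[
 \int_{-1/2}^{1/2}\int_0^\theta(|a|^2+|b|^2)\,dr\,dt\le\theta\bigl(\|\alpha_L\|_{L^2}^2+\|\beta_L\|_{L^2}^2\bigr)\le\frac\varepsilon2 .
\]
For $|t|\le\frac12$ we have $\int_0^{3/2}(|a|^2+|b|^2)\,dr=\mu([t-\frac32,t+\frac32])\ge\varepsilon$. Hence the integral of $|a|^2+|b|^2$ over $\{|t|\le\frac12,\ \theta\le r\le\frac32\}$ is at least $\varepsilon/2$.

Let $\chi=(3-r-|t|/2)_+$. It is supported in $\Delta(6L)$, and $\partial_u\chi\ge\frac14$ and $-\partial_v\chi\ge\frac14$ where $\chi>0$. Multiplying \eqref{eq:virial} by $\chi$ and integrating by parts, we find
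\[
 \iint\chi|a+b|^2\,du\,dv\ge\frac14\iint_{\{\chi>0\}}(v-u)(|a|^2+|b|^2)\,du\,dv\gtrsim\theta\varepsilon . \qedhere
\]
\end{proof}

\begin{prop}\label{prop:four}
There is an absolute constant $0<c_1<1$ with the following property. If $\eta=c_1\varepsilon$ and $\mu(I)\ge2\varepsilon$, then $I$ does not contain four intervals $I_j$ with disjoint interiors and $\mu(I_j)\ge\mu(I)-\eta$.
\end{prop}

\begin{proof}
Suppose that it does, and write $\mu=\mu(I)$. Take the shortest of the four intervals, and a second one that is separated from it by a third. The gap between the two is at least as long as the first. After time reversal, translation and scaling, the two intervals are $[s,0]$ and $[1,T]$ with $-1\le s<0$. Since $M(s,T)\le\mu$, \eqref{eq:M} gives
\begin{equation}\label{eq:flux}
 \int_0^T|a(s,v)|^2\,dv\le\eta,\qquad \int_s^1|b(u,T)|^2\,du\le\eta .
\end{equation}

\medskip
\noindent{\bf Step 1}: {\it Reduction to a bounded region.} Let $T'=\min(T,2)$ and $B(v)^2=\int_s^1|b(u,v)|^2\,du$. For $2\le v\le T$ and $s\le u\le1$ we have $v-u\ge v/2$, so \eqref{eq:ab} gives
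\[
 |a(u,v)|\lesssim|a(s,v)|+\frac{B(v)}v,\qquad |B'(v)|\lesssim\frac{|a(s,v)|}v+\frac{B(v)}{v^2}.
\]
Gronwall's inequality and \eqref{eq:flux} yield $B(T')^2\lesssim\eta$. Consequently
\begin{equation}\label{eq:heavy}
 M(1,T')=M(s,T')-B(T')^2\ge\mu-C\eta .
\end{equation}

\medskip
\noindent{\bf Step 2}: {\it The kinetic energy over the gap is small.} For $0\le u_1\le1$, integrate \eqref{eq:virial} over
\[
 \Omega=\{s\le u\le u_1,\ \max(u,0)\le v\le T'\}.
\]
There is no contribution from the axis, and the contribution from $\{v=0\}$ has a favorable sign. By \eqref{eq:flux} and Step 1,
\begin{equation}\label{eq:gap}
 \iint_\Omega|a+b|^2\,du\,dv+\int_{u_1}^{T'}(v-u_1)|a(u_1,v)|^2\,dv\le3B(T')^2+3\int_0^{T'}|a(s,v)|^2\,dv\lesssim\eta .
\end{equation}
In particular, $\iint_{\Delta([0,1])}|a+b|^2\,du\,dv\lesssim\eta$.

\medskip
\noindent{\bf Step 3}: {\it The energy stays near the axis.} Let $\delta=\frac1{100}$ and $[u_1,u_1+\delta]\subset[0,1]$. By \eqref{eq:heavy} and \eqref{eq:gap},
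\[
 M(u_1,u_1+\delta)=M(u_1,T')-\int_{u_1+\delta}^{T'}|a(u_1,v)|^2\,dv\ge\mu-C\eta-C\eta/\delta\ge\varepsilon ,
\]
provided $c_1$ is small. Hence every $t\in[\frac14,\frac34]$ is the center of an interval $L_t$ with $\mu(L_t)=\varepsilon$ and $6L_t\subset[0,1]$. By Vitali's lemma we can select finitely many of them so that the intervals $6L_t$ are disjoint and have total length $\gtrsim1$. Lemma~\ref{lem:kinetic} then gives $\iint_{\Delta([0,1])}|a+b|^2\,du\,dv\gtrsim\varepsilon$. For small $c_1$ this contradicts Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}(ii)]
Let $I$ be a compact interval with $\mu(I)>2\varepsilon$. Starting from the left, cut off consecutive subintervals on which $\mu$ equals $\mu(I)-\eta$, for as long as possible. By Proposition~\ref{prop:four} this can be done at most three times. So $I$ is a union of at most four intervals with $\mu\le\mu(I)-\eta$.

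Iterating, we partition any compact interval $I$ into at most $4^{E/\eta}=e^{C\kappa E}$ intervals $I_j=[t_{j-1},t_j]$ with $\mu(I_j)\le2\varepsilon$. A point $(u,v)\in\Delta(I)$ either lies in some $\Delta(I_j)$ or satisfies $u\le t_j<v$ for some $j$. Proposition~\ref{prop:small} and Lemma~\ref{lem:ext} therefore give $\|\alpha_I\|_{L^2}^2\lesssim Ee^{C\kappa E}$. We let $I$ increase to $\R$, and treat $\beta$ by time reversal.
\end{proof}

\section{Frequency localization}\label{sec:freq}

In this section $N$ is any closed manifold. The following proposition, combined with Theorem~\ref{thm:X}, gives the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:general}.

\begin{prop}\label{prop:XS}
Every radial wave map satisfies $\|\phi\|_S^2\lesssim\|\phi\|_X^2\log(2+\|\phi\|_X)$.
\end{prop}

Throughout the section $f=\alpha+\beta$ and $A=\|f\|_{L^2}$, so that $|a|\le f(v)$ and $|b|\le f(u)$.

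\subsection{The error terms}

All nonlinear errors at frequency $2^k$ will be bounded by the function $z_k$ defined by
\[
 m_k=\sup_{h\ge2^{-k}}\vartheta_h*f,\qquad \theta_k=\min\bigl(1,(1+A)2^{-k/2}m_k\bigr)^{1/2},\qquad z_k=\theta_km_k .
\]
These functions are summed by optimizing over scales, as in Hedberg \cite{Hedberg}.

\begin{lem}\label{lem:z}
We have $\sum_{k\in\Z}\|z_k\|_{L^2}^2\lesssim A^2\log(2+A)$.
\end{lem}

\begin{proof}
Since $m_k\lesssim\min(\cM f,2^{k/2}A)$, we have pointwise
\[
 z_k^2\lesssim\min\bigl((1+A)2^{-k/2}(\cM f)^3,\ (\cM f)^2,\ 2^kA^2\bigr).
\]
Use the first bound when $2^{k/2}\ge(1+A)\cM f$, and the third when $2^{k/2}\le\cM f/(1+A)$. Both sums are geometric. There remain $O(\log(2+A))$ values of $k$, so $\sum_kz_k^2\lesssim\log(2+A)(\cM f)^2$.
\end{proof}

Replacing $\phi$ by $\phi(2^{-k}\,\cdot)$ replaces $f$ by $2^{-k/2}f(2^{-k}\,\cdot)$. It preserves $A$ and turns $z_k$ into $z_0$, by the same $L^2$-preserving rescaling. We therefore write all pointwise estimates for $k=0$, and drop the index from $m$, $\theta$ and $z$. We shall use
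\begin{equation}\label{eq:zfacts}
 \min(\bar f,A\bar f^{\,2})\le z\lesssim\bar z
\end{equation}
and
\begin{equation}\label{eq:theta}
 \min\bigl(1,(1+r)^{-1/2}(\bar f(u)+\bar f(v))\bigr)\lesssim\min(\theta(u),\theta(v)).
\end{equation}
The first inequality in \eqref{eq:zfacts} holds because $\bar f\le m$. The second holds because $m$, and hence $z$, varies by a bounded factor on unit intervals. For \eqref{eq:theta}, note that $\bar f(u)\lesssim A$ and
\[
 \bar f(u)\lesssim(1+r)(\vartheta_{1+r}*f)(v)\le(1+r)m(v).
\]
Thus $(1+r)^{-1/2}\bar f(u)\lesssim(Am(v))^{1/2}$. Also $\min(1,\bar f(v))\le\theta(v)$. This bounds the left-hand side of \eqref{eq:theta} by $C\theta(v)$, and the bound by $C\theta(u)$ is symmetric.

\subsection{Localization in the time frequency}

Let $q\in C_c^\infty(\R\setminus\{0\})$ be real and even, with $q=1$ on $\{\frac14\le|\tau|\le4\}$. Let $Q_k$ be the Fourier multiplier in $t$ with symbol $q(2^{-k}\tau)$, and put $Q=Q_0$. In the next lemma $a$ and $b$ are regarded as $\R^n$-valued functions.

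\begin{lem}\label{lem:time}
There are functions $H_k\ge z_k$ with $\sum_k\|H_k\|_{L^2}^2\lesssim A^2\log(2+A)$ such that, after rescaling to $k=0$ and writing $H=H_0$,
\begin{equation}\label{eq:time}
 |Qa|\lesssim(1+r^{-1})\bar H(v),\qquad |Qb|\lesssim(1+r^{-1})\bar H(u).
\end{equation}
\end{lem}

\begin{proof}
Choose an orthonormal frame $e$ along $\phi$ that is parallel on $\{t=0\}$ and on every line $\{r=\mathrm{const}\}$. Write $a=e\ba$ and $b=e\bb$. In this frame $D_t=\partial_t$ and $D_r=\partial_r+\Gamma$, where $\Gamma$ is skew-symmetric and $\|\partial_t\Gamma\|\lesssim f(u)f(v)/r$. In particular $\|\Gamma\|\lesssim A^2/r$. With $L_\pm=\partial_t\pm(\partial_r+\Gamma)$, the system \eqref{eq:ab} becomes
\[
 L_-\ba=-\frac{\bb}{2r},\qquad L_+\bb=\frac{\ba}{2r}.
\]
Let $\tilde Q=\partial_t^{-1}Q$, $\tilde a=\tilde Q\ba$ and $\tilde b=\tilde Q\bb$. Then
\begin{equation}\label{eq:loc}
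 L_-Q\ba=-\frac{Q\bb}{2r}+[Q,\Gamma]\ba,\qquad L_+\tilde b=\frac{\tilde a}{2r}-[\tilde Q,\Gamma]\bb .
\end{equation}
Since $L_-\tilde b=2Q\bb-L_+\tilde b$, it follows that
\begin{equation}\label{eq:nf}
 L_-\Bigl(Q\ba+\frac{\tilde b}{4r}\Bigr)=\frac{2\tilde b-\tilde a}{8r^2}+[Q,\Gamma]\ba+\frac1{4r}[\tilde Q,\Gamma]\bb .
\end{equation}
These identities hold in distributions with continuous right-hand sides, so they can be integrated along light rays. As $\Gamma$ is skew-symmetric, $\bigl|(\partial_t\pm\partial_r)|Y|\bigr|\le|L_\pm Y|$. Every estimate below for $\ba$ on incoming rays has a counterpart for $\bb$ on outgoing rays, by time reversal. We also have the trivial bound
\begin{equation}\label{eq:triv}
 |Q\ba|\lesssim\bar f(v).
\end{equation}

\medskip
\noindent{\bf Step 1}: {\it The commutators.} Let $F(u,v)=\int\vartheta_1(s)f(u+s)f(v+s)\,ds$. Then
\[
 \|\Gamma(t+s,r)-\Gamma(t,r)\|\lesssim(1+|s|)^2F/r .
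\]
Since $Q$ and $\tilde Q$ have Schwartz kernels, this gives
\[
 |[Q,\Gamma]\ba|\lesssim\bar f(v)F/r,\qquad |[\tilde Q,\Gamma]\bb|\lesssim\bar f(u)F/r .
\]
On a ray $\{v=\mathrm{const}\}$, Minkowski's inequality gives $\|F\|_{L^2(dr)}\le A\bar f(v)$, and \eqref{eq:bar} gives
\[
 \|r^{-2}\bar f(v-2r)\|_{L^2(1,\infty)}\lesssim\|r^{-2}\bar f(v-2r)\|_{L^1(1,\infty)}\lesssim\bar f(v).
\]
Hence, on this ray and for every $\rho>0$,
\begin{equation}\label{eq:comm}
 \int_\rho^\infty|[Q,\Gamma]\ba|\,dr\lesssim\rho^{-1/2}A\bar f(v)^2,\qquad
 \int_1^\infty|[\tilde Q,\Gamma]\bb|\,\frac{dr}r\lesssim A\bar f(v)^2 .
\end{equation}

\medskip
\noindent{\bf Step 2}: {\it The region $r\ge\Lambda$.} Here $\Lambda\ge1$ is a constant to be chosen. For $R>\Lambda$ define, in $(t,r)$ coordinates,
\[
 G(s)=\sup_{\Lambda\le r\le R}|Q\ba(s-r,r)|+\sup_{\Lambda\le r\le R}|Q\bb(s+r,r)|,\qquad
 G^*(s)=|Q\ba(s-R,R)|+|Q\bb(s+R,R)| .
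\]
By \eqref{eq:triv}, $G\in L^2$. The functions $\tilde a$ and $Q\ba$ are convolutions in $t$ of $Q\ba$ with Schwartz functions, and likewise for $\bb$. Hence
\begin{equation}\label{eq:repro}
 |\tilde a|+|Q\ba|\lesssim\bar G(v),\qquad |\tilde b|+|Q\bb|\lesssim\bar G(u)\qquad\text{for }\Lambda\le r\le R .
\end{equation}
Integrate \eqref{eq:nf} along the incoming ray from radius $R$ to radius $r$. By \eqref{eq:comm}, the commutators contribute $O(A\bar f(v)^2)$. Taking the minimum with the trivial bound \eqref{eq:triv} and using \eqref{eq:zfacts}, we may replace this contribution by $O(z(v))$. Thus, with constants independent of $\Lambda$ and $R$,
\[
 \sup_{\Lambda\le r\le R}|Q\ba(v-r,r)|\lesssim G^*(v)+z(v)+\sup_{r\ge\Lambda}\frac{\bar G(v-2r)}r+\int_\Lambda^\infty\frac{\bar G(v)+\bar G(v-2r)}{r^2}\,dr .
\]
By \eqref{eq:bar}, the square of the supremum on the right is $O\bigl(\int_\Lambda^\infty\bar G(v-2r)^2r^{-2}\,dr\bigr)$. So the last two terms have $L^2_v$ norm $O(\Lambda^{-1/2}\|G\|_{L^2})$. We add the corresponding estimate for $\bb$ and fix $\Lambda$ large enough to absorb these terms. This gives
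\[
 \|G\|_{L^2}\lesssim\|G^*\|_{L^2}+\|z\|_{L^2}.
\]

Now restore the index $k$. We use the same frame and the same outer radius $R$ for all $k$, so that $G_k$ is a supremum over $2^{-k}\Lambda\le r\le R$. By Plancherel's theorem,
\[
 \sum_k\|G_k^*\|_{L^2}^2\lesssim\|\ba(\cdot,R)\|_{L^2_t}^2+\|\bb(\cdot,R)\|_{L^2_t}^2\lesssim A^2 .
\]
Let $R\to\infty$, and keep the notation $G_k$ for the increasing limit. By Lemma~\ref{lem:z}, the functions $H_k=G_k+z_k$ satisfy $\sum_k\|H_k\|_{L^2}^2\lesssim A^2\log(2+A)$. Moreover, \eqref{eq:repro} now holds for all $r\ge\Lambda$.

\medskip
\noindent{\bf Step 3}: {\it The region $r\le\Lambda$.} Fix $t_0$ and let
\[
 y(r)=\sup_{|t-t_0|\le r}\max(|Q\ba|,|Q\bb|)(t,r).
\]
A light ray followed in the direction of increasing $r$ stays in $\{|t-t_0|\le r\}$. By the first equation in \eqref{eq:loc}, its counterpart for $\bb$, \eqref{eq:comm} and \eqref{eq:repro},
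\[
 y(r)\le C\bar G(t_0)+Cr^{-1/2}A\bar f(t_0)^2+\int_r^\Lambda\frac{y(r')}{2r'}\,dr' .
\]
Gronwall's inequality gives
\[
 y(r)\lesssim r^{-1/2}\log(2\Lambda/r)\bigl(\bar G(t_0)+A\bar f(t_0)^2\bigr).
\]
Since also $y(r)\lesssim\bar f(t_0)$, \eqref{eq:zfacts} yields $y(r)\lesssim r^{-1}\bar H(t_0)$. Together with Step 2, this proves \eqref{eq:time} for $Q\ba$ and $Q\bb$.

\medskip
\noindent{\bf Step 4}: {\it Removing the frame.} As a matrix-valued function, $e$ satisfies $\|\partial_te\|\lesssim|\phi_t|\lesssim r^{-1/2}(f(u)+f(v))$. Hence
\[
 \|e(t+s,r)-e(t,r)\|\lesssim(1+|s|)^2\min\bigl(1,r^{-1/2}(\bar f(u)+\bar f(v))\bigr).
\]
By \eqref{eq:theta},
\[
 |Qa-e\,Q\ba|\lesssim(1+r^{-1})\theta(v)\bar f(v)\lesssim(1+r^{-1})\bar H(v).
\]
The same argument applies to $b$.
\end{proof}

\subsection{Localization in the spatial frequency}

\begin{proof}[Proof of Proposition~\ref{prop:XS}]
By scaling and Lemmas~\ref{lem:dom} and~\ref{lem:time}, it suffices to show that $P_0\phi$ is dominated by $H$ in the sense of \eqref{eq:dom}. We split $P_0\phi=P_0Q\phi+P_0(1-Q)\phi$. By symmetry we only estimate the $v$ derivatives.

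Let $\cK_0$ be the kernel of $P_0$ and write $\hat x=x/|x|$. For radial $Y$,
\begin{equation}\label{eq:Pv}
 \partial_vP_0Y(t,x)=\int\cK_0(x-y)\Bigl(\frac{1+\hat x\cdot\hat y}2\,\partial_vY+\frac{1-\hat x\cdot\hat y}2\,\partial_uY\Bigr)(t,y)\,dy ,
\end{equation}
and $1-\hat x\cdot\hat y\lesssim(1+|x-y|)/(1+|x|)$. We apply this to $Y=Q\phi$, for which $\partial_vY=(2r)^{-1/2}Qa$ and $\partial_uY=(2r)^{-1/2}Qb$. By \eqref{eq:time} and \eqref{eq:conv}, $P_0Q\phi$ is dominated by $H$. The singularity $|y|^{-3/2}$ at the origin is integrable and causes no difficulty.

For $\psi=P_0(1-Q)\phi$ we have two estimates. First, \eqref{eq:Pv} and \eqref{eq:conv}, together with $|a|\le f(v)$ and $|b|\le f(u)$, show that $\psi$ is dominated by $f$. Second, up to constant factors, $\nabla_{t,x}\psi$ is obtained from $\Box\phi$ by applying the multiplier
\[
 \frac{\varphi_0(\xi)(1-q(\tau))}{\tau^2-|\xi|^2}\,(\tau,\xi).
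\]
This multiplier is smooth and compactly supported in $\xi$. In $\tau$ it is a symbol of order $-1$, whose leading term is a multiple of $\varphi_0(\xi)/\tau$. Its kernel on $\R^{1+2}$ is therefore bounded and rapidly decreasing. Since $|\Box\phi|\lesssim f(u)f(v)/r$, \eqref{eq:conv} gives
\begin{equation}\label{eq:ell}
 |\nabla_{t,x}\psi|\lesssim(1+r)^{-1}\bar f(u)\bar f(v).
\end{equation}

At a point where $(1+r)^{-1/2}(\bar f(u)+\bar f(v))\le1$, \eqref{eq:ell} and \eqref{eq:theta} give $|\partial_v\psi|\lesssim(1+r)^{-1/2}z(v)$. At any other point, \eqref{eq:theta} shows that $\theta(u)\gtrsim1$ and $\theta(v)\gtrsim1$. There $\bar f(u)\lesssim z(u)$ and $\bar f(v)\lesssim z(v)$, and we use the first estimate. Since $z\lesssim\bar H$, in both cases $\partial_v\psi$ obeys \eqref{eq:dom}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The two propositions in this section complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:general}.

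\subsection{The logarithm is necessary}

\begin{prop}
For every closed manifold $N$ and all $E>0$, we have $K_N(E)\gtrsim\sqrt{E\log(2+E)}$.
\end{prop}

\begin{proof}
Let $\gamma\colon\R\to N$ be a unit speed geodesic, and let $\psi$ be a real radial free wave with $C_c^\infty$ data and energy $1$. Then $\phi=\gamma(\Lambda\psi)$ is a radial wave map of energy $\Lambda^2$. Since $\|\phi\|_S\gtrsim\|\nabla_{t,x}\phi(0)\|_{L^2}\gtrsim\Lambda$, we only need to consider large $\Lambda$.

We use the standard facts that $\|\nabla_x\psi(t)\|_{L^2}\to1$ as $t\to\infty$, that $\|\nabla_x^2\psi(t)\|_{L^2}\lesssim1$, and that
\[
 |\nabla_x\psi|\lesssim(1+t)^{-1/2}(1+|t-r|)^{-3/2}\qquad\text{for }t\ge0 .
\]
Fix $\rho$ and $t_0>2\rho$, independent of $\Lambda$, such that for $t\ge t_0$,
\[
 \|\nabla_x\psi(t)\|_{L^2}\ge\tfrac12,\qquad \|\nabla_x\psi(t)\|_{L^2(|t-r|\ge\rho)}\le\tfrac1{10}.
\]
Let $t_0\le t\le\Lambda$ and $\nu=\Lambda t^{-1/2}$. We show that at time $t$ a fixed fraction of the energy lies at frequencies comparable to $\nu$.

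By the chain rule, $\|\nabla_x^2\phi(t)\|_{L^2}\lesssim\Lambda\nu$. So for a large constant $C_1$, the part of $\nabla_x\phi(t)$ with frequencies $|\xi|\ge C_1\nu$ has $L^2$ norm at most $\Lambda/10$.

For the low frequencies, let $\chi$ be a smooth cutoff in $t-r$, equal to $1$ for $|t-r|\le\rho$ and supported in $\{|t-r|\le2\rho\}$. Write
\[
 \nabla_x\phi=\nabla_x(\chi\phi)-\phi\nabla_x\chi+(1-\chi)\nabla_x\phi .
\]
As $\phi$ is bounded, $\|\chi\phi\|_{L^2}+\|\phi\nabla_x\chi\|_{L^2}\lesssim t^{1/2}=\Lambda/\nu$. The part of $\nabla_x\phi(t)$ with $|\xi|\le\nu/C_1$ therefore has norm at most $C\Lambda/C_1+C\Lambda^{1/2}+\Lambda/10$. This is at most $\Lambda/5$ when $C_1$ and $\Lambda$ are large.

Since $\|\nabla_x\phi(t)\|_{L^2}\ge\Lambda/2$, there is $k$ with $2^k\sim\nu$ and $\|\nabla_x\phi_k(t)\|_{L^2}\gtrsim\Lambda$. As $t$ varies, $\nu$ covers $[\Lambda^{1/2},\Lambda t_0^{-1/2}]$, so we find at least $c\log\Lambda$ different values of $k$. Hence $\|\phi\|_S^2\gtrsim\Lambda^2\log\Lambda$.
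\end{proof}

\subsection{Exponential growth for hyperbolic surfaces}

\begin{prop}
If $N$ is a closed surface of curvature $-1$, then $K_N(E)\gtrsim e^{E/(8\pi)}$ for all large $E$.
\end{prop}

\begin{proof}
Write the metric of the hyperbolic plane as $e^{-2y_2}dy_1^2+dy_2^2$. A map of the form $(y_1,y_2)=(t,h(r))$ is a wave map exactly when $h$ solves Liouville's equation $\Delta h=e^{-2h}$. We take the classical solution $h=\log\frac{1+r^2}2$, and call the resulting wave map $\Phi$. It satisfies
\[
 |\Phi_t|=\frac2{1+r^2},\qquad |\Phi_t|^2+|\Phi_r|^2=\frac4{1+r^2},
\]
so its energy in $\{r\le R\}$ is $2\pi\log(1+R^2)$.

For large $R$, choose a smooth function $\varsigma$ with $0\le\varsigma'\le1$ that equals $r$ for $r\le R$ and is constant for $r\ge R+1$. Project the data
\[
 \bigl(\Phi(0,\varsigma(r)),\ \varsigma'(r)\Phi_t(0,\varsigma(r))\bigr)
\]
to $N$ by the covering map, and let $\phi$ be the corresponding radial wave map. Its energy is at most $4\pi\log R+C$. By finite speed of propagation, $\phi$ equals the projection of $\Phi$ on $\{|t|+r\le R\}$.

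Time translation acts on $\Phi$ by isometries of the target. So for $|t|\le R/2$ we have, uniformly in $R$,
\[
 |\phi_t(t,0)|=2,\qquad |\nabla_x\phi_t|\lesssim1\ \text{ for }r\le1,\qquad |\phi_t|\le2\ \text{ for }r\le R/2 .
\]
The region $r\ge R/2$ contributes $O(R^{-1})$ to $P_{\le k_0}\phi_t(t,0)$ for $k_0\ge0$, by the energy bound and the decay of the kernel. Hence there is $k_0$, independent of $R$, such that $|P_{\le k_0}\phi_t(t,0)|\ge1$ for $|t|\le R/2$ and all large $R$.

On the other hand, $\partial_t\phi_k$ is reproduced by convolution with a Schwartz kernel at scale $2^{-k}$. The Cauchy-Schwarz inequality on dyadic annuli gives
\[
 \|\partial_t\phi_k(\cdot,0)\|_{L^2_t}\lesssim2^{k/2}\|\partial_t\phi_k\|_{LE}\le2^{k/2}\|\phi_k\|_{S_k}.
\]
Summing over $k\le k_0$, we obtain $R^{1/2}\lesssim\|\phi\|_S$. It remains to choose $R=e^{(E-C)/(4\pi)}$.
\end{proof}

\end{document}
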